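\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dz}[1]{\langle #1\rangle}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Non-simply connected Fatou components]{H\'enon maps with non-simply connected Fatou components}
\author{Claude}
\date{Autonomous unpublished manuscript}

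\begin{abstract}
An {\sl exotic rotation domain} of a volume preserving H\'enon map is a Fatou component without periodic points on which the iterates generate the action of a two-dimensional torus. We determine these components up to biholomorphism: they are exactly the bounded pseudoconvex Reinhardt domains fibered in disks over an annulus of finite modulus. All of them occur in a single two-parameter family, with a linearization that is smooth up to the boundary. We also prove that dissipative H\'enon maps have attracting Herman rings with any prescribed Jacobian, modulus and Diophantine rotation number.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

By the maximum principle, every bounded Fatou component of a polynomial in one variable is a disk. For H\'enon maps the theory of Bedford and Smillie leaves room for recurrent components that are not simply connected, both in the volume preserving and in the dissipative case. Boc Thaler, Bracci and Peters \cite{BBP} set the goal of describing the complex geometry of invariant Fatou components, and singled out the existence of these two kinds as open problems. Krikorian \cite{Kr} has since shown that both exist. Here we determine which complex manifolds arise.

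\begin{definition}
A bounded Fatou component of a volume preserving H\'enon map is an {\sl exotic rotation domain} if
\begin{enumerate}
\item the closure of the group of iterates preserving it has dimension two,
\item it contains no periodic point.
\end{enumerate}
\end{definition}

For $0<T<\infty$ and a convex function $\varphi:(0,T)\to\R$ let
\[
A_T=\{z: 0<\log|z|<T\},\qquad
D_\varphi=\{(z,w)\in A_T\times\C: |w|<e^{-\varphi(\log|z|)}\}.
\]

\begin{theorem}\label{main}
A complex manifold is biholomorphic to an exotic rotation domain of a H\'enon map if and only if it is biholomorphic to some $D_\varphi$.

More precisely, there is a polynomial automorphism $G$ of $\C^2$ such that for every $T$ and $\varphi$ there is a diagonal linear map $\Lambda$ for which $\Lambda\circ G$ is a volume preserving H\'enon map with an invariant exotic rotation domain $\Omega$, and a biholomorphism $D_\varphi\to\Omega$ that extends to a $C^\infty$ diffeomorphism between neighborhoods of the closures.
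\end{theorem}

The necessity is elementary; the content of the theorem is that there is no further restriction. The dissipative counterpart is the following.

\begin{theorem}\label{diss}
Let $0<|\delta|<1$, let $0<T<\infty$, and let $\vartheta\in\R$ be Diophantine. There is a H\'enon map with Jacobian $\delta$ that has an invariant recurrent Fatou component whose limit set is biholomorphic to $A_T$, with the map acting on it by $z\mapsto e^{2\pi i\vartheta}z$.
\end{theorem}

The examples in \cite{Kr}, which explain numerical observations of Ushiki, are quadratic maps with Jacobian close to $e^{2\pi i/3}$. The existence theorems there do not identify the component. To our knowledge the biholomorphic type was not known for any exotic rotation domain, nor the modulus for any Herman ring of a H\'enon map.

\subsection{Fatou components of polynomial automorphisms}

By a {\sl H\'enon map} we mean a polynomial automorphism $F$ of $\C^2$ that is polynomially conjugate to a finite composition of maps $(x,y)\mapsto(p(x)-ay,x)$ with $\deg p\ge2$. Equivalently, $\deg F^{\circ n}$ grows exponentially \cite{FM}. The Jacobian $\delta$ is constant, and the set $K(F)$ of points with bounded full orbit is compact. We use two known results.

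\begin{itemize}
\item[(A)] If $|\delta|=1$, the bounded Fatou components are the components of the interior of $K(F)$. Each is periodic, and the iterates preserving it generate a compact abelian Lie group of dimension one or two, its {\sl rank}. On an invariant component of rank two, $F$ is biholomorphically conjugate to a diagonal unitary map of a pseudoconvex Reinhardt domain. This domain either contains the origin or is homotopy equivalent to a circle. See \cite{FM,BS,BBD}, and the accounts in \cite{Be} and \cite[\S1.3]{Kr}.
\item[(B)] If $|\delta|<1$, an invariant Fatou component containing a recurrent point is the basin either of an attracting fixed point or of a complex curve $\Sigma$, its {\sl limit set}. This curve is closed in the component, it is a disk or an annulus, and $F$ acts on it as an irrational rotation \cite{BS}. An annular limit set is called a {\sl Herman ring}.
\end{itemize}

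Our maps have very large degree. We do not decide whether Herman rings exist when $|\delta|<(\deg F)^{-2}$, the range in which invariant components were classified in \cite{LP}; this is asked in \cite{Kr}. Nor do we treat rotation domains of rank one.

\subsection{Methods and earlier work}

We obtain invariant annuli by unfolding a fixed point whose eigenvalues satisfy $\lambda_1^4\lambda_2=1$. They lie near the curves $Z^4W=\text{const}$. Resonances of this kind were used in \cite{BRS} to construct a non-recurrent component biholomorphic to $\C\times\C^*$. The annuli persist by a KAM argument, which follows the method of \cite{CCL}. For persistence in strongly dissipative families see \cite{Ya}.

To prescribe the component we cut off one piece at a time, each time moving the frequencies close to a resonance. The model for such a limiting process is the construction of Siegel disks with smooth boundary, due to P\'erez-Marco and to Avila, Buff and Ch\'eritat \cite{ABC}. Two new difficulties arise. First, a cut must act in one direction only. Second, the resonances must actually obstruct linearization. For a polynomial in one variable this is automatic, since no iterate is the identity. Here the obstruction is a transcendental function of the frequencies, known only on a Cantor set. We continue it to complex frequencies, in the spirit of \cite{CMS}, up to a point where the annulus collapses onto the fixed point, and compute it there.

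\subsection{Outline of the paper}

Section 2 contains the small divisor estimates. In Section 3 we construct the family of maps and their invariant annuli, and prove non-linearizability at resonances (Proposition \ref{resonance}). In Section 4 we carry out the cuts (Proposition \ref{cut}) and prove Theorem \ref{main}. Theorem \ref{diss} is proved in Section 5, and Section 6 gives examples.

\section{Preliminaries}

Let $M=(\C/2\pi i\Z)\times\C$, with coordinates $(\theta,w)$ and the flat metric. We identify $M$ with $\C^*\times\C$ by $z=e^\theta$. For $\alpha\in\C^2$ we always write $\lambda=e^{2\pi i\alpha_1}$, $\mu=e^{2\pi i\alpha_2}$ and
\[
R_\alpha(\theta,w)=(\theta+2\pi i\alpha_1,\mu w),\qquad R'_\alpha=\diag(1,\mu).
\]
A subset of $M$ is {\sl Reinhardt} if it is invariant under all $R_\alpha$ with $\alpha$ real. A holomorphic map $P$ from a Reinhardt domain to $\C^2$ is a sum of terms
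\[
e^{j_1\theta}w^{j_2}\,(p_j,\;q_jw),\qquad j\in\Z^2,
\]
and we call $j$ the {\sl index} of the term. We say that $P$ is {\sl of higher order} if only indices with $j_2\ge1$ occur, and that a map $g$ is {\sl normalized} if $g-\id$ is of higher order. Conjugation by normalized maps preserves the class of maps $R_\alpha+P$ with $P$ of higher order.

The coordinates on $\C^2$ are $(Z,W)$, and $u=Z^4W$. For $c\ne0$ and $|w|<1$ let
\[
\Xi_c(\theta,w)=\bigl(e^\theta(1-w)^{-2/3},\ c\,e^{-4\theta}(1-w)^{5/3}\bigr).
\]
This map is injective, with inverse
\begin{equation}\label{inverse}
\theta=\log Z-\tfrac23\log(u/c),\qquad w=1-c/u,
\end{equation}
and $\Xi_c^*(dZ\wedge dW)=c\,\omega$, where $\omega=e^{-3\theta}d\theta\wedge dw$.

For $x\in\C$ put $\dz{x}=\dist(x,\Z)$. A vector $\alpha\in\R^2$ is {\sl non-resonant} if $\dz{j\cdot\alpha}>0$ for all $j\in\Z^2\setminus\{0\}$. We write $\alpha\in\mathcal D$ if $\inf_{j\neq0}|j|^3\dz{j\cdot\alpha}>0$.

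\begin{lemma}\label{arith}
\begin{enumerate}
\item There is $0<c_0<1$ such that every disk of radius $t\le1$ in $\R^2$ contains a point $\alpha$ with $\dz{j\cdot\alpha}\ge c_0t|j|^{-3}$ for all $j\ne0$.
\item For $\alpha^0\in\mathcal D$ there is $0<\gamma<1$ with the following property. If $k\in\Z^2$ is primitive and large, and $p\in\Z$ satisfies $|p-k\cdot\alpha^0|\le1$, then the compact set $B(k,p)$ of all $\beta\in\R^2$ with
\[
k\cdot\beta=p,\qquad |\beta-\alpha^0|\le2/|k|,\qquad \dz{j\cdot\beta}\ge\gamma|j|^{-11}\quad(j\notin\Z k)
\]
has positive length.
\item If $\alpha$ is given by (1) for a disk centered at $\beta\in B(k,p)$, then $\dz{j\cdot\alpha}\ge\frac12c_0\gamma|j|^{-15}$ for $j\notin\Z k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $\sigma\le1/2$ the set $\{\dz{j\cdot\alpha}<\sigma\}$ meets the disk in at most $2t|j|+2$ strips of width $2\sigma/|j|$, hence in area at most $16t\sigma$. Take $\sigma=c_0t|j|^{-3}$ and sum over $j$.

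(2) Choose $\gamma$ with $\dz{j\cdot\alpha^0}\ge2\gamma|j|^{-3}$. The first two conditions define a segment of length at least $2/|k|$, on which the third holds whenever $|j|^4\le\gamma|k|/2$. For $j\notin\Z k$ the function $j\cdot\beta$ has slope at least $1/|k|$ along the segment, so $j$ excludes length $O(|k||j|^{-11})$. The sum over the remaining $j$ is $O(|k|^{-5/4})$.

(3) If $2t|j|^{12}\le\gamma$, use the bound for $\beta$. Otherwise use the bound in (1).
\end{proof}

For a compact connected Reinhardt set $X$, let $X_r$ be its open $r$-neighborhood and $\|\cdot\|_r$ the supremum norm on $X_r$. Given $\beta\in\R^2$, let $\Pi P$ be the sum of the terms of $P$ whose index satisfies $j\cdot\beta\in\Z$. It is the average of $(R')^{-1}P\circ R$ over the closed group generated by $R_\beta$. Hence $\Pi$ increases neither the supremum norm of a map nor that of its derivative.

\begin{lemma}\label{newton}
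Let $0<4\eta<r\le1$ and $0<\gamma\le1$. Suppose that $\dz{j\cdot\beta}\ge\gamma|j|^{-11}$ whenever $j\cdot\beta\notin\Z$, and let $P$ be holomorphic on $X_r$. The following hold with constants depending only on $X$.
\begin{enumerate}
\item The equation $\phi\circ R_\beta-R'_\beta\phi=P-\Pi P$ has a unique solution with $\Pi\phi=0$, and $\|\phi\|_{r-\eta}\le C\gamma^{-1}\eta^{-13}\|P\|_r$.
\item If $\gamma^{-1}\eta^{-14}\|P\|_r\le c$, then $g=\id+\phi$ is injective on $X_{r-2\eta}$, and
\[
g^{-1}\circ(R_\beta+P)\circ g=R_\beta+\Pi P+Q,\qquad \|Q\|_{r-4\eta}\le C\gamma^{-1}\eta^{-14}\|P\|_r^2.
\]
\item If $\beta$ is non-resonant, $P$ is of higher order and $\|P\|_r\le c(r)\gamma$, then there is an injective normalized $g$ on $X_{r/2}$ with $(R_\beta+P)\circ g=g\circ R_\beta$ and $|g-\id|\le C(r)\|P\|_r/\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maps $R_t$ with $|\im t|\le c\eta$ send $X_{r-\eta}$ into $X_r$. So the term of index $j$ is bounded on $X_{r-\eta}$ by $Ce^{-c\eta|j|}\|P\|_r$, and solving term by term gives (1).

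In (2), both $\|\phi\|_{r-\eta}/\eta$ and $\|D\phi\|_{r-3\eta/2}$ are small, so $g$ is injective on $X_{r-2\eta}$ and its image contains $X_{r-3\eta}$. The bound for $Q$ follows from Cauchy's estimates and the identity
\[
(R_\beta+P)\circ g=g\circ R_\beta+\Pi P+(P\circ g-P).
\]

In (3), $\Pi$ annihilates all maps of higher order. Iterate (2) with $\eta_i=2^{-i-5}r$. The successive errors, divided by $\gamma$, satisfy $x_{i+1}\le C(r)2^{14i}x_i^2$. Hence the changes of coordinates converge in $C^1$.
\end{proof}

We next prove persistence of invariant annuli, allowing complex frequencies. For a compact interval $I$ let $S_r=\{\theta:\dist(\re\theta,I)<r\}$. Let $S_r^+$ be the smallest strip containing $S_r$ and $S_r+2\pi i\alpha_1$. Write $\phi^+(\theta)=\phi(\theta+2\pi i\alpha_1)$, and let $[\phi]$ be the constant Fourier coefficient of $\phi$. A {\sl pair} $(H,a)$ consists of a number $a\in\C$ and a holomorphic curve $H(\theta)=(\theta+\phi(\theta),\psi(\theta))$ in $M$ with $[\phi]=0$. Its {\sl size} on a strip is $|a|+\sup|(\phi,\psi)|$.

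\begin{lemma}\label{persist}
Given $\tau,B,s>0$ there are $C,\gamma_0>0$, independent of $I$, with the following property. Let $|\im\alpha|\le B$, $\gamma\le\gamma_0$ and
\[
\dz{j\cdot\alpha}\ge\gamma|j|^{-\tau}\qquad(j\ne0,\ |j_2|\le1).
\]
Let $\cF_a:S_{4s}\times\{|w|<s\}\to M$, $|a|<\gamma$, be a holomorphic family such that
\begin{enumerate}
\item $\cF_a^*\omega=\lambda^{-3}\mu\,\omega$,
\item $|\cF_a-R_\alpha|\le\Delta+B|a|$, where $\Delta\le\gamma^5$,
\item at $a=w=0$ the first component of $\partial_a\cF_a$ is within $1/2$ of $1$.
\end{enumerate}
Then there is a pair $(H,a)$ of size at most $C\Delta/\gamma$ on $S_{3s}^+$ with $\cF_a\circ H=H^+$. Every pair $(\tilde H,\tilde a)$ of size at most $\gamma^3$ on $S_{2s}^+$ satisfies
\begin{equation}\label{stable}
|\tilde a-a|+\sup_{S_s^+}|\tilde H-H|\le C\gamma^{-1}\sup_{S_{2s}}|\cF_{\tilde a}\circ\tilde H-\tilde H^+|.
\end{equation}
The pair $(H,a)$ is unchanged when $I$ is shrunk. It depends continuously, respectively holomorphically, on parameters if $\alpha$ and $\cF$ do.
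\end{lemma}

\begin{proof}
Let $s\le r\le7s/2$, and consider a pair with $|a|+\|(\phi,\psi)\|_{C^1}\le\gamma^3$ on $S_r^+$. Put
\begin{equation}\label{frame}
E=\cF_a\circ H-H^+,\qquad \mathbf n=\Bigl(0,\frac{e^{3\phi}}{1+\phi'}\Bigr),\qquad A=(H',\mathbf n).
\end{equation}
We have $D\cF_a(H)H'=(H')^++E'$. By (1), the matrix $(A^+)^{-1}D\cF_a(H)A$ has determinant $\mu e^{3E_1}$. It therefore equals
\begin{equation}\label{triang}
\begin{pmatrix}1&\sigma\\0&\mu\end{pmatrix}+O(|E|+|E'|),
\end{equation}
where $\sigma=O(\gamma^3)$ is its upper right entry. The second derivatives of $\cF$ in $(\theta,w,a)$ are $O(1/\gamma)$. So $v=(A^+)^{-1}\partial_a\cF_a(H)$ is bounded and $|v_1-1|\le2/3$.

Given $y$ on $S_r$, consider the following system for $(\xi,\dot a)$:
\begin{equation}\label{linear}
\begin{gathered}
\xi_1-\xi_1^++\sigma\xi_2+\dot av_1=y_1,\qquad \mu\xi_2-\xi_2^++\dot av_2=y_2,\\
[(1+\phi')\xi_1]=0.
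\end{gathered}
\end{equation}
Its divisors $1-\lambda^n$ ($n\ne0$) and $\mu-\lambda^n$ have modulus at least $c\gamma(1+|n|)^{-\tau}\max(1,|\lambda^n|)$. Dividing by them thus takes bounded functions on $S_r$ to bounded functions on $S^+_{r-\eta}$, with norm $O(\gamma^{-1}\eta^{-\tau-1})$. The second equation gives $\xi_2$ in terms of $\dot a$. In the mean of the first equation $\dot a$ then has coefficient $[v_1]+O(\gamma^2)$, so $\dot a=O(\sup|y|)$ is determined. The first and third equations give $\xi_1$. Hence the solution is unique, and
\begin{equation}\label{linest}
|\dot a|+\sup_{S^+_{r-\eta}}|\xi|\le C\gamma^{-1}\eta^{-2\tau-2}\sup_{S_r}|y|.
\end{equation}

Take $y=-(A^+)^{-1}E$. By \eqref{triang} and Taylor's formula, the pair $(H+A\xi,a+\dot a)$ has error at most $C\gamma^{-3}\eta^{-4\tau-5}\sup|E|^2$ on $S_{r-\eta}$. Start from $H=(\theta,0)$, $a=0$, and iterate with geometrically decreasing $\eta$. Since $\Delta\le\gamma^5$, the errors decay superexponentially and the corrections have total $C^1$ norm $O(\Delta/\gamma)$. This gives $(H,a)$. The iterates do not depend on the choice of strips and converge uniformly, which proves the last assertions of the lemma.

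For \eqref{stable}, use the matrix $A$ of the solution and write $\tilde H-H=A\xi$, $\dot a=\tilde a-a$. Let $d_r=|\dot a|+\sup_{S_r^+}|\xi|$, and let $\tilde\Delta$ be the supremum on the right of \eqref{stable}. By \eqref{linest},
\[
d_{r-\eta}\le C\gamma^{-1}\eta^{-2\tau-2}(d_r^2/\gamma+\tilde\Delta),\qquad d_{2s}=O(\gamma^3).
\]
Apply this with $\eta=s/4,s/8,\dots$. As long as $d_r^2/\gamma>\tilde\Delta$ the values $d_r$ decay superexponentially, so $d_{3s/2}^2/\gamma\le\tilde\Delta$. One more application, with $\eta=s/2$, gives \eqref{stable}.
\end{proof}

\section{Invariant annuli and their resonances}

Write $O_m$ for terms of degree at least $m$ in $(Z,W)$, and fix $N=400$. Our model is the germ
\[
G_0(Z,W)=\bigl(Z(1-u)^{-2/3},\ W(1-u)^{5/3}\bigr),
\]
which has Jacobian $1$.

\begin{lemma}\label{G}
There is a polynomial automorphism $G=G_0+O_N$ of Jacobian $1$ such that the following hold for invertible diagonal maps $\Lambda$.
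\begin{enumerate}
\item $\Lambda G$ is a H\'enon map, and $K(\Lambda G)$ is bounded locally uniformly in $\Lambda$.
\item Suppose that $\Lambda$ has eigenvalues $\xi$ and $\xi^l$, in either order, where $\xi$ is a primitive $L$-th root of unity, $1<l<L$ and $l\equiv1\pmod{N-1}$. Let $\mathbf e$ be the coordinate vector with eigenvalue $\xi$. Then no curve $\chi(t)=t\mathbf e+O(t^2)$ satisfies $\Lambda G(\chi(t))=\chi(\xi t)+O(t^{l+1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
A {\sl shear} in the direction $v$ is a map $\id+y^mv$, where $m\ge2$ and $y$ is a nonzero linear form with $y(v)=0$. A homogeneous divergence free vector field of degree $m$ has a Hamiltonian of degree $m+1$, which is a combination of powers of any $m+2$ pairwise independent linear forms. Arguing degree by degree, as in \cite{An}, we find a composition of shears $G_1=G_0+O_N$. We may take their directions distinct from each other and from $(1,-1)$, and let the last shear be $(Z+W^N,W)$. Let $b$ be transcendental over the field generated by the coefficients of $G_1$, and put
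\[
G=G_1\circ G_2,\qquad G_2=\id+b(Z+W)^N(1,-1).
\]

The top degree parts of $F=\Lambda G$ and $F^{-1}$ are nonzero multiples of $(Z+W)^d(1,0)$ and $W^d(1,-1)$. Thus $\deg F^{\circ n}=d^n$. Moreover $\max(|F(q)|,|F^{-1}(q)|)\ge2|q|$ for large $|q|$, locally uniformly in $\Lambda$. This proves (1).

In (2), the equation determines the Taylor coefficients $\chi_j$ for $1<j<l$, and in degree $l$ there is one scalar obstruction. It is a polynomial in $b$ whose coefficients are algebraic over the above field, so it suffices to show that this polynomial is nonzero. A term of $G$ containing $b^i$ has degree at least $1+i(N-1)$, with equality only for the terms of $G_2$. By induction $\chi_j$ has degree at most $(j-1)/(N-1)$ in $b$, and the coefficient of $b^{(l-1)/(N-1)}$ in the obstruction is the obstruction for $\Lambda G_2$ with $b=1$.

For the latter map let $x(t)=t+\dots$ be the sum of the two coordinates of $\chi$. The obstruction is a nonzero multiple of the coefficient $(x^N)_l$, and for $1<j<l$
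\[
x_j=\pm\kappa_j\,(x^N)_j,\qquad \kappa_j=\frac1{\xi^{j-1}-1}-\frac1{\xi^{j-l}-1},
\]
with a sign independent of $j$. As $(x^N)_l\in\Q(\xi)$, Galois conjugation allows us to assume $\xi=e^{2\pi i/L}$. Then
\[
i\kappa_j=\frac12\Bigl(\cot\frac{\pi(j-1)}L+\cot\frac{\pi(l-j)}L\Bigr)>0.
\]
By induction $x_j$ is a positive multiple of $(\mp i)^{(j-1)/(N-1)}$ when $j\equiv1\pmod{N-1}$, and is zero otherwise. All nonzero terms of $(x^N)_l$ therefore have the same argument, and there is at least one.
\end{proof}

For $\alpha\in\C^2$ with $\epsilon=|\alpha_2|>0$ small, let
\[
\Lambda_\alpha=\diag(\lambda\mu^{-2/3},\lambda^{-4}\mu^{5/3}),\qquad c(\alpha)=1-1/\mu.
\]
At the point $\Xi_{c(\alpha)}(\theta,w)$ we have $1-u=\mu^{-1}(1-\mu w)/(1-w)$. Hence, for $|w|<1/2$,
\begin{equation}\label{model}
\Lambda_\alpha G_0\circ\Xi_{c(\alpha)}=\Xi_{c(\alpha)}\circ R_\alpha.
\end{equation}
Fix a small $\epsilon_0>0$. We call $\alpha$ {\sl admissible} if $|\im\alpha_1|\le2$, $0<\epsilon<\epsilon_0$ and
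\[
\dz{j\cdot\alpha}\ge\epsilon^3|j|^{-16}\qquad(j\ne0,\ |j_2|\le1).
\]
The strips $S_r$ now refer to the interval $I=[\frac15\log\epsilon,\frac1{20}\log\epsilon]$.

\begin{proposition}\label{rings}
For admissible $\alpha$ there are $\alpha'=\alpha+O(\epsilon^{16})$ and an injective holomorphic map
\[
\Psi_\alpha=\Xi_{c(\alpha')}\circ\bigl(\id+O(\epsilon^{16})\bigr)\quad\text{on }S^+_{1/4}\times\{|w|<1/3\}
\]
such that $F_\alpha:=\Lambda_{\alpha'}G$ has Jacobian $\lambda^{-3}\mu$ and
\[
f_\alpha:=\Psi_\alpha^{-1}\circ F_\alpha\circ\Psi_\alpha=R_\alpha+P_\alpha\quad\text{on }S_{1/8}\times\{|w|<1/4\},
\]
where $P_\alpha=O(\epsilon^{16})$ is of higher order. These objects are continuous in $\alpha$, holomorphic along holomorphic disks of admissible parameters, and locally Lipschitz on the set of real admissible parameters.
\end{proposition}

\begin{proof}
For $|a|<\epsilon^3$ put $\alpha'=\alpha+\frac a{2\pi i}(1,3)$, so that $\det\Lambda_{\alpha'}=\lambda^{-3}\mu$. On the image of $S_2\times\{|w|<1/2\}$ under $\Xi_{c(\alpha')}$, both $|Z|$ and $|W|$ lie between constant multiples of $\epsilon^{4/5}$ and $\epsilon^{1/20}$. Replacing $G_0$ by $G$ thus changes each coordinate by a relative amount $O(\epsilon^{19})$. By \eqref{inverse} and \eqref{model},
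\[
\cF_a:=\Xi_{c(\alpha')}^{-1}\circ\Lambda_{\alpha'}G\circ\Xi_{c(\alpha')}=R_{\alpha'}+O(\epsilon^{19}).
\]
Lemma \ref{persist}, with $s=1/2$ and $\gamma=\epsilon^3$, gives a pair $(H,a)$ of size $O(\epsilon^{16})$. Use this value of $a$, and set $\Psi_\alpha=\Xi_{c(\alpha')}\circ(H+w\mathbf n)$ with $\mathbf n$ as in \eqref{frame}. Then $P_\alpha$ is of higher order by \eqref{triang}. The pair belonging to a nearby parameter $\tilde\alpha$ solves the equation for $\alpha$ with error $O(|\alpha-\tilde\alpha|)$, so \eqref{stable} gives the Lipschitz bound.
\end{proof}

Fix a small $\epsilon_*>0$. By Lemma \ref{arith}(1) there is $\alpha^*\in\R^2$ with $\epsilon_*/2<\alpha^*_2<\epsilon_*$ and $\dz{j\cdot\alpha^*}\ge\frac15c_0\epsilon_*|j|^{-3}$. Let $O$ be a small open disk about $\alpha^*$ on which $\epsilon_*/2<\alpha_2<\epsilon_*$, and put
\[
\cP=\{\alpha\in O:\ \dz{j\cdot\alpha}>\epsilon_*^2|j|^{-16}\ \text{ for } j\ne0,\ |j_2|\le1\}.
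\]
Then $\alpha^*\in\cP\cap\mathcal D$. Every $\alpha\in\cP$ is admissible, and $F_\alpha$ preserves volume.

\begin{proposition}\label{resonance}
Let $k=(m,n)$ with $n\ge2$, where $L=|m|>5$ is a prime with $L\equiv5\pmod{4(N-1)}$. Let $p\in\Z$, and suppose that $L$ divides neither $n$ nor $p$. Let $B\subset\cP\cap\{k\cdot\beta=p\}$ be a compact set of positive length on which $\dz{j\cdot\beta}\ge\gamma|j|^{-11}$ for some $\gamma>0$ and all $j\notin\Z k$. Then for some $\beta\in B$ no normalized map conjugates $R_\beta$ to $f_\beta$ near any circle $\{\re\theta=x,\ w=0\}$.
\end{proposition}

\begin{proof}
We first define an obstruction to linearization. Assuming that it vanishes on $B$, we show that it vanishes along a path on which $\epsilon\to0$, and derive a contradiction at the end of that path.

Parametrize the complex line $k\cdot\alpha=p$ by
\[
\alpha(\zeta)=\bigl(\zeta,-\tfrac mn(\zeta-\zeta_0)\bigr),\qquad \zeta_0=p/m.
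\]
Each $j\cdot\alpha(\zeta)$ is an affine function of $\zeta$ with real coefficients. So for real $\zeta_1$ and $\im\zeta>0$,
\begin{equation}\label{cone}
\dz{j\cdot\alpha(\zeta)}\ge\frac{\im\zeta}{|\zeta-\zeta_1|}\dz{j\cdot\alpha(\zeta_1)},\qquad
\dz{j\cdot\alpha(\zeta)}\ge\Bigl|j_1-\frac mnj_2\Bigr|\im\zeta .
\end{equation}
The last quantity is at least $\im\zeta/n$ when $j\notin\Z k$.

\smallskip
\noindent{\sl Step 1: The obstruction.}

We look for a formal solution $g=\id+\sum_{i\ge1}w^i(\phi_i(\theta),\psi_i(\theta)w)$ of $f_\alpha\circ g=g\circ R_\alpha$. At order $i$ the equation prescribes $\mu^i\phi_i^+-\phi_i$ and $\mu(\mu^i\psi_i^+-\psi_i)$. The prescribed values are polynomial in the earlier coefficients and linear in the derivatives of $P_\alpha$ along $w=0$. For $i\le n+1$ the only vanishing divisor is that of index $k$. So the orders $i<n$ have unique solutions, and at order $n$ the coefficients of $e^{m\theta}$ give an obstruction $\mathcal C(\zeta)\in\C^2$. If $\mathcal C(\zeta)=0$, the orders $n$ and $n+1$ can be solved too.

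Suppose that the proposition fails. Then $\mathcal C=0$ on $B$, which we regard as a set of real values of $\zeta$.

\smallskip
\noindent{\sl Step 2: $\mathcal C(\zeta_0+iy)=0$ for all small $y>0$.}

Fix a small $y_0>0$ and replace $B$ by a compact subset of positive length and diameter less than $y_0$. The set
\[
U=\{\zeta:\dist(\re\zeta,B)<\im\zeta<y_0\}
\]
is a Jordan domain with rectifiable boundary containing $B$. By \eqref{cone}, all points of $\overline U$ are admissible and satisfy $\dz{j\cdot\alpha}\ge\frac12\gamma|j|^{-11}$ for $j\notin\Z k$. So $\mathcal C$ is continuous on $\overline U$ and holomorphic in $U$. By the Riesz--Privalov theorem \cite[Chapter 6]{Po}, such a function cannot vanish on a boundary set of positive length unless it vanishes identically.

Take $\zeta_1\in B$, and let $d=|\zeta_1-\zeta_0|$ and $y_1=\min(d,1)$. Consider the polygonal path through $\zeta_1$, $\zeta_1+iy_1$, $\zeta_0+iy_1$, $\zeta_0$, without its endpoints. On it $\epsilon\le\epsilon_*|\zeta-\zeta_0|/d\le\sqrt2\epsilon_*$. We claim that it has a neighborhood on which
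\[
\dz{j\cdot\alpha}\ge\tfrac14\epsilon^2|j|^{-16}\qquad(j\ne0,\ |j_2|\le1).
\]
On the first segment, and on the second if $d\le1$, the factor in the first inequality of \eqref{cone} is at least $1/\sqrt2$. On the third segment, if $d\le1$, it is at least $\epsilon/(\sqrt2\epsilon_*)$. In these cases the claim follows from $\alpha(\zeta_1)\in\cP$. If $d>1$, then $|m/n|<\epsilon_*$, and $\im\zeta\ge\epsilon$ on the last two segments. There the second inequality of \eqref{cone} gives $\dz{j\cdot\alpha}\ge\epsilon/2$ for $j_1\ne0$, while $\dz{\alpha_2}=\epsilon$. This proves the claim.

Thus $\mathcal C$ is holomorphic near the path, and so vanishes along it.

\smallskip
From now on $\zeta=\zeta_0+iy$ with $y\to0^+$, and constants may depend on $k$. Put
\[
(\nu,\,l,\,Y_0)=\begin{cases}\bigl(1/12,\ L-4,\ Z^l\partial_W\bigr)&\text{if }m>0,\\[2pt] \bigl(1/6,\ (L-1)/4,\ W^l\partial_Z\bigr)&\text{if }m<0.\end{cases}
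\]
In both cases $l\equiv1\pmod{N-1}$. We work in the region $\re\theta=\nu\log\epsilon+O(1)$, $|w|<1/4$. It lies in the domain of $f_\alpha$, and on its image $|Z|\asymp\epsilon^\nu$ and $|u|\asymp\epsilon$. Vectors are measured in the coordinates $(\log Z,\log W)$, or equivalently in $(\theta,w)$.

\smallskip
\noindent{\sl Step 3: There are holomorphic vector fields $V$ near the origin, depending on $\zeta$, and a constant $c_1\ne0$, such that on this region}
\begin{equation}\label{defect}
F_\alpha^*V-V=c_1Y_0+o(|Y_0|).
\end{equation}

The linear part of $F_\alpha$ tends to $\Lambda_0=\diag(\rho,\rho^{-4})$, where $\rho=e^{2\pi i\zeta_0}$ is a primitive $L$-th root of unity. Give $Z^iW^j$ the weight $i-4j$. The Poincar\'e--Dulac procedure provides a polynomial map $\Theta$, holomorphic in $\Lambda$ near $\Lambda_0$, such that
\[
\tilde F:=\Theta^{-1}\circ\Lambda G\circ\Theta=\Bigl(Z\!\!\sum_{i\ge-1,\,j\ge0}\!\!a_{ij}Z^iW^j,\ \ W\!\!\sum_{i\ge0,\,j\ge-1}\!\!b_{ij}Z^iW^j\Bigr)+O_{3L},
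\]
where the sums are finite and contain only weights divisible by $L$. Since $G_0$ involves only weight zero, we can take $\Theta=\id+O_N$.

The coefficient of $\tilde F$ corresponding to $Y_0$ is $b_{l,-1}$ if $m>0$ and $a_{-1,l}$ if $m<0$. It is nonzero at $\Lambda_0$. Otherwise the image under $\Theta$ of the $Z$-axis, respectively the $W$-axis, would contradict Lemma \ref{G}(2), with $\xi=\rho$, respectively $\xi=\rho^{-4}$.

Let $q\ge1$. On our region a monomial $Z^iW^j$ of weight $qL$ has size $\epsilon^{\nu qL+j}$, and one of weight $-qL$ has size $\epsilon^{(1/4-\nu)qL+i/4}$. Among the monomials of nonzero weight the unique largest is therefore $Z^l/W$, of size $\epsilon^{L/12-1}$, if $\nu=1/12$. It is $W^l/Z$, of size $\epsilon^{L/12-1/4}$, if $\nu=1/6$. The remainder $O_{3L}$ has relative size $O(\epsilon^{L/4-1})$, which is smaller still.

Let $V_0=Z\partial_Z-4W\partial_W$. It multiplies each monomial by its weight. In logarithmic coordinates $V_0$ is constant, $D\tilde F$ and $D\Theta$ tend to the identity, $\Theta-\id\to0$, and
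\[
\tilde F^*V_0-V_0=-(D\tilde F)^{-1}\bigl(V_0\log(\tilde F_1/Z),\ V_0\log(\tilde F_2/W)\bigr).
\]
Taking $\Lambda=\Lambda_{\alpha'}$ and $V=\Theta_*V_0$ gives \eqref{defect}.

\smallskip
\noindent{\sl Step 4: The contradiction.}

By Step 2 the equations of Step 1 can be solved through order $n+1$. Their nonzero divisors are bounded below by a constant times $\epsilon$, and $P_\alpha=O(\epsilon^{16})$. We obtain a map $g=\id+O(\epsilon^{15})$, polynomial in $w$, such that $h=\Psi_\alpha\circ g$ satisfies
\[
h^{-1}\circ F_\alpha\circ h=R_\alpha+O(w^{n+2}).
\]
Let $v$ be the $\theta$-component of $h^*V$. The $\theta$-component of $h^*(F_\alpha^*V-V)$ is then $v\circ R_\alpha-v+O(w^{n+1})$. Its coefficient of $e^{m\theta}w^n$ is zero, because $\lambda^m\mu^n=1$.

On the other hand $h=\Xi_c\circ(\id+o(1))$ with $c=c(\alpha')$. By \eqref{inverse} the $\theta$-component of $\Xi_c^*Y_0$ is
\[
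-\tfrac23c^{-1}e^{m\theta}(1-w)^{1-2L/3}\quad(m>0),\qquad -\tfrac53c^{\,l}e^{m\theta}(1-w)^{(5l+2)/3}\quad(m<0).
\]
The first exponent is negative. The second is not an integer, since $l\equiv1\pmod3$. In both cases the coefficient of $w^n$ is nonzero. Cauchy's formula on the torus $\re\theta=\nu\log\epsilon$, $|w|=1/8$ shows that the error in \eqref{defect} cannot cancel it when $\epsilon$ is small. This is the required contradiction.
\end{proof}

\section{Exotic rotation domains}

Fix $T$ and $\varphi$, and choose $\epsilon_*$ so small that the interval $I$ of $\alpha^*$ is longer than $T$. Let $\mathcal V=\{\re\theta\in\operatorname{int}I,\ |w|<1/5\}$. If $O$ is small, $f_\alpha$ and $\Psi_\alpha$ are defined near $\overline{\mathcal V}$ and are Lipschitz in $\alpha\in\cP$.

Conjugating by a dilation of $w$ makes $P_{\alpha^*}$ as small as we wish. By Lemma \ref{newton}(3), an injective normalized map therefore conjugates $R_{\alpha^*}$ to $f_{\alpha^*}$ near any given compact subannulus of $\mathcal V\cap\{w=0\}$. The domain $D_\varphi$ is bounded, because $\varphi$ is bounded below. After translating $\theta$ and dilating $w$ we obtain a copy $D\subset M$ of $D_\varphi$ such that this conjugacy is defined near $\overline D$ and takes values in $\mathcal V$.

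Let $\alpha\in\cP$ be non-resonant. There is at most one normalized germ $g_\alpha$ along $D\cap\{w=0\}$ with $f_\alpha\circ g_\alpha=g_\alpha\circ R_\alpha$, since a normalized map commuting with $R_\alpha$ is the identity. If it exists, let
\[
h_\alpha=\Psi_\alpha\circ g_\alpha,
\]
and let $D_\alpha\subset M$ be the domain of convergence of the Laurent series of $h_\alpha$. Otherwise let $D_\alpha=\varnothing$. The domain $D_\alpha$ is logarithmically convex and contains $(\theta,tw)$, $|t|\le1$, along with $(\theta,w)$. On it $F_\alpha\circ h_\alpha=h_\alpha\circ R_\alpha$, so $h_\alpha(D_\alpha)\subset K(F_\alpha)$. Our aim is to find $\alpha$ with $D_\alpha=D$.

\begin{lemma}\label{compact}
Let $U\supset D$ be a Reinhardt domain, and let $\alpha^n\to\alpha$ be non-resonant points of $\cP$ with $U\subset D_{\alpha^n}$. Then $U\subset D_\alpha$, and $h_{\alpha^n}\to h_\alpha$ locally uniformly on $U$.
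\end{lemma}

\begin{proof}
By Lemma \ref{G}(1) the maps $h_{\alpha^n}$ are uniformly bounded on $U$. For any limit $h$, the germ $\Psi_\alpha^{-1}\circ h$ is normalized and conjugates $R_\alpha$ to $f_\alpha$. By uniqueness $h=h_\alpha$.
\end{proof}

Call $\alpha\in\cP\cap\mathcal D$ {\sl good} if $g_\alpha$ extends to an injective holomorphic map from a neighborhood of $\overline D$ into $\mathcal V$. Thus $\alpha^*$ is good.

Let $q\in M\setminus\overline D$ have nonzero $w$-coordinate. In the plane with coordinates $(\re\theta,\log|w|)$, take the interior of the convex hull of the images of $D$ and $q$. Let $D^q$ be the corresponding Reinhardt domain, including the centers $w=0$ of its fibers. If $D_\alpha$ contains $D$ and $q$, then it contains $D^q$.

\begin{proposition}\label{cut}
Let $\alpha^0$ be good and let $q$ be as above. There is a sequence of good parameters $\alpha\to\alpha^0$ such that $g_\alpha\to g_{\alpha^0}$ uniformly on a fixed neighborhood of $\overline D$, and $D^q\not\subset D_\alpha$.
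\end{proposition}

\begin{proof}
We choose a nearby resonant parameter whose resonant monomial is much smaller on $D$ than somewhere in $D^q$. We simplify the map until its resonant part dominates, and then leave the resonance by an amount comparable to that part.

\smallskip
\noindent{\sl Step 1: Choice of the resonance.}

In the logarithmic image of $D^q$, take a segment from a point of $D$ to a point $q'\notin\overline D$. Let $Y\subset D^q$ be the compact Reinhardt set of points on or below this segment, including those with $w=0$, and put $X=\overline D\cup Y$. If the segment ends soon after leaving $\overline D$ and $s>0$ is small, then $g_{\alpha^0}$ maps $X_{6s}$ injectively into $\mathcal V$, and $Y_{6s}\subset D^q$.

The logarithmic image of $\overline D$ is closed, convex, stable under downward translations, and contained in a half-strip $\{x_0\le x\le x_1,\ y\le y_0\}$. It is therefore strictly separated from $q'$ by an open cone of linear forms $k$ with $k_2>0$. After shrinking $s$ and the cone, there is $c>0$ such that for integral $k$ in the cone
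\begin{equation}\label{sep}
\sup_{\overline D_{3s}}|z^{k_1}w^{k_2}|\le e^{-c|k|}\,|z^{k_1}w^{k_2}|(q').
\end{equation}
Since $5$ does not divide $4(N-1)$, Dirichlet's theorem gives arbitrarily large $k$ in the cone that are as in Proposition \ref{resonance}. Choose an integer $p$, not divisible by $k_1$, with $|p-k\cdot\alpha^0|\le1$.

For large $k$ the points of $B(k,p)$ belong to $\cP$, and so do the points $\alpha$ near $\alpha^0$ described in Lemma \ref{arith}(3). Indeed, $k_2\ge2$, so the bounds of that lemma imply the inequalities defining $\cP$ for all $j$ outside a finite set independent of $k$. The finitely many remaining inequalities hold near $\alpha^0$.

Choose $\beta\in B(k,p)$ by Proposition \ref{resonance}, and let $\Pi$ be its projection. If $P$ is of higher order on $X_r$, $r\le3s$, then $\Pi P$ contains only the indices $k,2k,\dots$. Cauchy's estimates on the torus through $q'$ and \eqref{sep} give
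\begin{equation}\label{decay}
\sup_{\overline D_r}|\Pi P|\le Ce^{-c|k|}\sup_Y|\Pi P|.
\end{equation}
Below, constants do not depend on $k$ or on the step $i$, and $o(1)$ refers to $|k|\to\infty$.

\smallskip
\noindent{\sl Step 2: Iteration at the resonance.}

For $\alpha\in\cP$ near $\alpha^0$ put $\tilde f_\alpha=g_{\alpha^0}^{-1}\circ f_\alpha\circ g_{\alpha^0}$ on $X_{5s}$. This family is Lipschitz and $\tilde f_{\alpha^0}=R_{\alpha^0}$. Hence $\tilde f_\beta=R_\beta+P_0$, with $P_0$ of higher order and bounded by $\Delta_0:=C/|k|$. Let
\[
\Delta_{i+1}=\Delta_i^{3/2},\qquad \eta_i=\Delta_i^{1/100},\qquad r_0=3s,\qquad r_{i+1}=r_i-4\eta_i.
\]
For large $k$ all $r_i$ exceed $2s$. Start with $\Phi_0=\id$. Suppose that $\Phi_i$ is normalized and injective on $X_{r_i+\eta_i}$, and that
\[
\Phi_i^{-1}\circ\tilde f_\beta\circ\Phi_i=R_\beta+P_i,\qquad \|P_i\|_{r_i}\le\Delta_i.
\]
Put $\kappa_i=\sup_{Y_{r_{i+1}}}|\Pi P_i|$. If $\kappa_i>\Delta_{i+1}/2$, we stop. Otherwise we apply Lemma \ref{newton}(2) and set $\Phi_{i+1}=\Phi_i\circ(\id+\phi)$. Its remainder $Q$ is $O(\Delta_i^{1.86})$, so \eqref{decay} gives $\|P_{i+1}\|_{r_{i+1}}\le\Delta_{i+1}$. The map $\phi$ has $C^1$ norm $O(\Delta_i^{0.86})$, so $\Phi_i=\id+o(1)$ in $C^1$, uniformly in $i$.

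The process stops. Otherwise $g_{\alpha^0}\circ\lim\Phi_i$ would linearize $f_\beta$, contrary to the choice of $\beta$. Write $\Phi,P,\Delta,\eta,r,\kappa$ for the data at the last step. Then
\[
\kappa\le\Delta,\qquad \Delta^{1.86}=o(\kappa).
\]
Let $t>0$ be a small constant, to be fixed in Step 4. By Lemma \ref{arith}(1) choose $\alpha$ with
\[
|\alpha-\beta|\le t\kappa,\qquad \dz{j\cdot\alpha}\ge c_0t\kappa|j|^{-3}\quad(j\ne0).
\]
By Step 1, $\alpha\in\cP\cap\mathcal D$. On $X_r$ we have
\begin{equation}\label{detuned}
\Phi^{-1}\circ\tilde f_\alpha\circ\Phi=R_\alpha+\hat P,\qquad \hat P=P+O(t\kappa),
\end{equation}
with $\hat P$ of higher order.

\smallskip
\noindent{\sl Step 3: The parameter $\alpha$ is good, and $g_\alpha\to g_{\alpha^0}$ on $\overline D_s$.}

Apply Lemma \ref{newton}(2) to \eqref{detuned}, viewed as a perturbation of $R_\beta$. Since $R_\alpha-R_\beta$ has index zero, a normalized change of coordinates $\id+o(1)$ brings the map to the form
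\[
R_\alpha+\Pi\hat P+O(\Delta^{1.86}).
\]
By \eqref{decay} this is $R_\alpha+o(\kappa)$ on $\overline D_{2s}$. Lemma \ref{newton}(3), with Diophantine constant $c_0t\kappa$, linearizes it on $\overline D_s$ by an injective normalized map $\id+o(1)$.

\smallskip
\noindent{\sl Step 4: If $t$ is small, then $D^q\not\subset D_\alpha$ for large $k$.}

Suppose that $D^q\subset D_\alpha$ along a subsequence. By Lemma \ref{compact}, the map $\tilde g=g_{\alpha^0}^{-1}\circ\Psi_\alpha^{-1}\circ h_\alpha$ tends to the identity on $Y_{5s}$. Thus $\tilde g^{-1}\circ\Phi=\id+\psi$ is defined on $Y_{r+\eta}$, with $\psi=o(1)$ in $C^1$, and
\[
(\id+\psi)\circ(R_\alpha+\hat P)=R_\alpha\circ(\id+\psi).
\]
Expanding this identity, we obtain on $Y_r$
\begin{equation}\label{expand}
\psi\circ R_\beta-R'_\beta\psi+(\id+D\psi\circ R_\beta)P=O(t\kappa+\Delta^2/\eta).
\end{equation}
In particular $\psi\circ R_\beta-R'_\beta\psi=O(\Delta)$. By Lemma \ref{newton}(1) and Cauchy's estimates, $D\psi-D\Pi\psi=O(\Delta\eta^{-14})$ on $Y_{r-2\eta}$.

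Replace $D\psi$ by $D\Pi\psi$ in \eqref{expand} and apply $\Pi$. The first two terms cancel. Multiplication by $D\Pi\psi\circ R_\beta$ commutes with $\Pi$, because $\Pi\psi$ is equivariant under the group over which we average. Hence on $Y_{r-2\eta}$
\[
(\id+D\Pi\psi\circ R_\beta)\,\Pi P=O(t\kappa+\Delta^{1.86}).
\]
As $D\Pi\psi=o(1)$, this gives $\kappa\le Ct\kappa+o(\kappa)$ with $C$ independent of $t$. For $t<1/(2C)$ we have a contradiction.
\end{proof}

\begin{proposition}\label{realize}
There is a non-resonant $\alpha\in\cP$ such that $h_\alpha$ maps $D$ biholomorphically onto an invariant exotic rotation domain of $F_\alpha$, and $h_\alpha|_D$ extends to a $C^\infty$ embedding of a neighborhood of $\overline D$.
\end{proposition}

\begin{proof}
Let $(q_n)$ be dense in $M\setminus(\overline D\cup\{w=0\})$. The non-resonant points of $\cP$ form a countable intersection of open sets $\mathcal U_n\subset O$. Starting from $\alpha^0=\alpha^*$, we choose good parameters $\alpha^n$ and closed disks $O_n\subset\mathcal U_n$ centered at $\alpha^n$, nested and with radii tending to zero.

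Apply Proposition \ref{cut} to $\alpha^{n-1}$ and $q_n$. Fix a smooth cutoff function $\chi_n$, equal to $1$ near $\overline D$ and supported in the neighborhood given there. Take $\alpha^n$ so far along the sequence that it is interior to $O_{n-1}$ and
\[
\|\chi_n(g_{\alpha^n}-g_{\alpha^{n-1}})\|_{C^n}<2^{-n}\sigma,
\]
where $\sigma>0$ is a small constant. We have $D^{q_n}\not\subset D_{\alpha^n}$. By Lemma \ref{compact} we can choose $O_n$ so that the same holds for every non-resonant parameter in $O_n\cap\cP$.

The limit $\alpha$ is a non-resonant point of $\cP$. The map
\[
g=g_{\alpha^*}+\sum_{n\ge1}\chi_n(g_{\alpha^n}-g_{\alpha^{n-1}})
\]
is smooth and, for small $\sigma$, embeds a neighborhood of $\overline D$ into $\mathcal V$. On $D$ it is holomorphic, normalized, and conjugates $R_\alpha$ to $f_\alpha$. Hence $D\subset D_\alpha$, and $h_\alpha=\Psi_\alpha\circ g$ on $D$. The open set $D_\alpha$ contains no $q_n$, and $D$ is the interior of its closure. Thus $D_\alpha=D$.

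The domain $h_\alpha(D)\subset K(F_\alpha)$ lies in an invariant bounded Fatou component $\Omega$, of rank two because $\alpha$ is non-resonant. Let $\Upsilon:\Omega\to D'$ be the conjugacy given by (A). The coordinates of $\Upsilon\circ h_\alpha$ are eigenfunctions of $R_\alpha$, hence monomials. This map is injective and has nonzero Jacobian along $w=0$. So, up to the order of the coordinates, it is an automorphism
\[
\iota(z,w)=(c_1z^{\pm1},c_2z^jw)
\]
of $\C^*\times\C$. Now $\Upsilon^{-1}\circ\iota$ extends $h_\alpha$ to the Reinhardt domain $\iota^{-1}(D'\cap(\C^*\times\C))$, which therefore equals $D$. Since $\iota(D)$ stays away from $\{0\}\times\C$, it follows that $D'=\iota(D)$. Thus $\Omega=h_\alpha(D)$, and $\Omega$ contains no periodic point.
\end{proof}

\begin{proposition}\label{necessary}
Every exotic rotation domain is biholomorphic to some $D_\varphi$.
\end{proposition}

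\begin{proof}
After passing to an iterate, (A) gives a linearizing biholomorphism $h:D'\to\Omega$. The Reinhardt domain $D'$ omits the origin, so it is homotopy equivalent to a circle and must meet an axis. By pseudoconvexity it meets only one. We may therefore write
\[
D'=\{r_1<|z|<r_2,\ |w|<e^{-\varphi(\log|z|)}\},\qquad 0\le r_1<r_2\le\infty,
\]
with $\varphi$ convex. Since $h$ is bounded, $\varphi$ is finite by Liouville's theorem.

We exclude $r_1=0$ by the argument used for limit sets in \cite[\S2]{BT}. If $r_1=0$, then $h(\cdot,0)$ extends to a holomorphic disk whose center $q\in\overline\Omega$ is a fixed point. Small translates of a closed subdisk have their boundaries in $\Omega$, so by the maximum principle they lie in $K(F)$. Hence $q$ is an interior point of $K(F)$, and $q\in\Omega$, a contradiction. In the same way $r_2<\infty$.
\end{proof}

Theorem \ref{main} is the combination of Propositions \ref{realize} and \ref{necessary}.

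\section{Attracting Herman rings}

In this section we prove Theorem \ref{diss}. Here the frequencies stay fixed. We deform a map with a very wide ring into one with a very thin ring, and show that the modulus varies continuously.

Put $\alpha_1=\vartheta$ and choose $\alpha_2$ so that $\lambda^{-3}\mu=\delta$. Since $\im\alpha_2>0$, the arithmetic hypothesis of Lemma \ref{persist} holds for some $\tau$ and all small $\gamma$. Fix $\rho>1$ with $6\log\rho<T$.

\smallskip
\noindent{\sl Step 1: A family of invariant annuli.}

The map $\Xi_1$ sends $\partial_\theta$ and $w\partial_w$ to the polynomial vector fields
\[
V_0=Z\partial_Z-4W\partial_W,\qquad V_1=(u-1)\bigl(\tfrac23Z\partial_Z-\tfrac53W\partial_W\bigr),
\]
of divergence $-3$ and $1$. So $\Xi_1\circ R_\alpha\circ\Xi_1^{-1}$ is the time one map of $2\pi i(\alpha_1V_0+\alpha_2V_1)$. This field is the sum of a linear field and finitely many generators of shears. By the product formula for flows, as in \cite{An}, its time one map is a limit of polynomial automorphisms of Jacobian $\delta$, locally uniformly on $\Xi_1(\{|w|<1\})$.

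Let $F$ be such an approximation, of degree $d\ge2$. By Jung's theorem its top degree part is $y^dv$, with $y$ a linear form and $v$ a vector. Composing with linear maps of determinant $1$ near the identity, we make both coefficients of $y$ and both coordinates of $v$ nonzero. For $0\le t\le1$ and $n\ge2d$ put
\[
\Gamma_t(Z,W)=\bigl(Z_1,\ W+t(Z_1/\rho)^n\bigr),\qquad Z_1=Z+t(W/\rho)^n,
\]
and
\[
F_{a,t}=\Gamma_t\circ\diag(e^{-a},e^a)\circ F.
\]
All these maps have Jacobian $\delta$. For $t>0$ their top degree part is a nonzero multiple of $y^{dn^2}(0,1)$, so they are H\'enon maps.

In the coordinates $\Xi_1$ the diagonal factor is $(\theta+a,\,1-e^{3a}(1-w))$. Choose $s$ so small that, for $I=\{0\}$, the image of $S_{4s}\times\{|w|<s\}$ under $\Xi_1$ is relatively compact in the bidisk of radius $\rho$. On this bidisk $\Gamma_t\to\id$ locally uniformly as $n\to\infty$. If $F$ is a good enough approximation and $n$ is large, Lemma \ref{persist} therefore applies to $\Xi_1^{-1}\circ F_{a,t}\circ\Xi_1$, with $I=\{0\}$ for all $t$, and with $I=[-T,T]$ for $t=0$. We obtain maps $F^t=F_{a(t),t}$ and curves $h^t=\Xi_1\circ H$, continuous in $t$, such that
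\[
F^t(h^t(\theta))=h^t(\theta+2\pi i\vartheta).
\]

Let $J_t$ be the largest open interval containing $0$ such that $h^t$ extends holomorphically to $\{\re\theta\in J_t\}$. The extension takes values in $K(F^t)$. It is an immersion, since the zero set of its derivative is rotation invariant. It is also injective. Indeed, $h^t(\theta_1)=h^t(\theta_2)$ implies $h^t(\theta_1+ix)=h^t(\theta_2+ix)$ for all real $x$, and the coefficient of $e^\theta$ in $h^t$ is nonzero. Finally, the integral of $Z^3W\,dZ$ over $h^t(\{\re\theta=0\})$ is close to $2\pi i$, so this loop bounds no holomorphic disk.

\smallskip
\noindent{\sl Step 2: If $n$ is large, then $|J_1|<T<|J_0|$.}

The second inequality holds by construction. For $t>0$ let $m\ge1$ be the least number bounding $|q|$ on $K(F^t)$. Each of the two terms added by $\Gamma_t$ is $O(m^d)$ along orbits in this invariant set. Hence, for $q\in K(F^t)$,
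\begin{equation}\label{apriori}
|Z(q)|,\ \ |e^{a(t)}W(F(q))|\ \le\ \rho\,(Cm^d/t)^{1/n}.
\end{equation}
Since $W\circ F$ contains the monomial $W^d$, it follows that $m\le C(m^d/t)^{1/n}$. Thus $m\le C/t$, with $C$ independent of $n$.

As $n\to\infty$, \eqref{stable} gives $a(1)\to a(0)$, and $h^1\to h^0$ near $\re\theta=0$. Suppose that $J_1$ contains $3\log\rho$ or $-3\log\rho$ for infinitely many $n$. By Vitali's theorem, $h^1\to h^0$ along a subsequence on the circle $\re\theta=2\log\rho$, respectively $\re\theta=-2\log\rho$. But $h^0$ is close to $(e^\theta,e^{-4\theta})$, so this contradicts the first, respectively the second, bound in \eqref{apriori}. Hence $|J_1|\le6\log\rho<T$. We now fix $n$.

\smallskip
\noindent{\sl Step 3: There is $t>0$ with $|J_t|=T$.}

By the bound on $K(F^t)$ and Vitali's theorem, $|J_t|$ is upper semicontinuous on $(0,1]$. It remains to prove lower semicontinuity on $[0,1]$.

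Let $I\subset J_{t_0}$ be a compact interval containing $0$, and let $s$ be small. Choose a holomorphic vector field $\mathbf n$ along $h^{t_0}$ with $\det((h^{t_0})',\mathbf n)=e^{-3\theta}$. Reparametrizing $w$ in $h^{t_0}+w\mathbf n$ gives an embedding $\Psi$ of a neighborhood of $\overline{S_{5s}}\times\{0\}$ with $\Psi^*(dZ\wedge dW)=\omega$. In these coordinates $F^{t_0}-R_\alpha$ is of higher order. After a dilation of $w$, the maps $F^t$ with $t$ near $t_0$ are therefore as close to $R_\alpha$ as we wish on $S_{4s}\times\{|w|<s\}$.

Compose them with $(\theta+a,e^{3a}w)$ and apply Lemma \ref{persist}, obtaining a pair $(H,a)$ on $S_{3s}$. Near $\re\theta=0$ there is a second solution: the curve $h^t$, with $a=0$, written in these coordinates and normalized by a small translation of $\theta$. By \eqref{stable} for the interval $\{0\}$, the two solutions coincide. Hence $I\subset J_t$, as required.

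\smallskip
\noindent{\sl Step 4: The Fatou component.}

Take $t>0$ with $|J_t|=T$. In the coordinates of Step 3, the map $F^t$ contracts $w$ and changes $\re\theta$ by $O(w)$. So the annulus $h^t(\{\re\theta\in J_t\})$ lies in an invariant Fatou component. Its points are recurrent, so it is contained in the limit set $\Sigma$ given by (B).

Identify $\Sigma$ with a round disk or annulus on which $F^t$ is a rotation. Then $h^t$ becomes an injective eigenfunction of an irrational rotation, and so has the form $ce^{\pm\theta}$. The disk is excluded by the last remark of Step 1. By the maximality of $J_t$, the image of $h^t$ is all of $\Sigma$. This proves Theorem \ref{diss}. \qed

\section{Examples}

Taking $\varphi=0$ in Theorem \ref{main} shows that $A_T\times\D$ is biholomorphic to a Fatou component of a H\'enon map, for every $T$.

Taking $T=2$ and $\varphi(x)=-\frac12\log(x(2-x))$ gives, after a dilation of $z$, the domain
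\[
\{(z,w)\in\C^*\times\C:(\log|z|)^2+|w|^2<1\}.
\]
Its defining function is strictly plurisubharmonic, and the linearization extends to a diffeomorphism of the closures. The corresponding Fatou component is therefore a bounded strongly pseudoconvex domain with $C^\infty$ boundary diffeomorphic to $S^1\times S^2$.

\end{document}
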